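# Tightness of the maximum of branching random walk and branching Brownian motion in arbitrary bounded environments, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider branching Brownian motion on $\mathbb R^d$, or a centred continuous-time branching random walk on $\mathbb Z^d$ with light-tailed jumps. Let the branching rate be any function of position that is bounded above and away from zero. We prove that the maximal displacement, in any direction or in any norm, is tight around its median. The tails are exponential, with constants independent of time and of the environment. For random environments, tightness was known only in dimension one, and Kriechbaum asked whether it holds in higher dimensions. We also allow deaths, site-dependent jump rates and arbitrary sets of catalysts, and prove tightness conditionally on local growth. The main tool is a backward Harnack inequality for the heterogeneous Fisher–KPP equation. The proof has a parallel in Bulinskaya's decomposition of a catalytic branching random walk into a growth phase and a final run.

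## 1. Introduction

### 1.1. The problem and previous results

For homogeneous branching Brownian motion and branching random walk, the maximum has fluctuations of order one [2, 4, 5, 18]. Černý and Drewitz [10] asked whether this remains true when the branching rate is a random function of position. The known answers are one-dimensional.

- Kriechbaum [15] proved tightness along subsequences for the nearest-neighbour walk on $\mathbb Z$ in a bounded i.i.d. environment.
- Černý, Drewitz and Oswald [11] proved quenched tightness for branching Brownian motion on $\mathbb R$. Their environment is stationary, mixing and Hölder continuous, and satisfies a condition on the speed.
- Kriechbaum [16] proved annealed tightness on $\mathbb Z$ of the maximum and of hitting times, under the same speed condition. He asked whether an analogous result holds on $\mathbb Z^d$ [16, §1.1, question (ii)].
- Černý and Dalessi [9] proved quenched tightness for the nearest-neighbour walk on $\mathbb Z$ in a bounded i.i.d. environment without the speed condition. They observed that it can also be removed from [11].

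The proofs in [9, 11] count sign changes of solutions of parabolic equations. The proof in [16] uses independence of successive passage times. Both methods require dimension one.

For $d\ge2$ there are shape theorems in random environments [12] and in periodic ones [1]. Fluctuations of order one have been established in environments with special structure:

- finitely many catalysts [7, 8];
- compactly supported branching rates [20];
- certain angle-dependent rates in the plane [3];
- periodic rates on the line [17].

To my knowledge, no tightness result was available for random environments in dimension $d\ge 2$.

### 1.2. Setting

Particles move independently in a space $E$ according to one of two motions.

**(BM)** $E=\mathbb R^d$, and the motion is standard Brownian motion.

**(RW)** $E=\mathbb Z^d$, and a particle jumps from $x$ to $x+y$ at rate $q(x,y)$, where $q_-(y)\le q(x,y)\le q_+(y)$. The walk with rates $q_-$ is irreducible, and $\sum_y q_+(y)e^{\lambda|y|}<\infty$ for every $\lambda$.

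The motion is *centred* in case (BM), and in case (RW) if $q(x,y)=q(y)$ and $\sum_y yq(y)=0$.

A particle at $x$ branches at rate $\xi(x)\in[0,b]$. It is then replaced by $k\ge0$ particles at $x$ with probability $p_k(x)$. We assume that all the laws $p(x)$ are stochastically dominated by one integer random variable $\nu\ge1$ with $\mathbb E[\nu\log\nu]<\infty$. The Borel function $(\xi,p)$ is the *environment*. It is deterministic and otherwise arbitrary.

Write $\mathbb P_x$ for the law of the process started from one particle at $x$, and $\mathbb P=\mathbb P_0$. Let $\mathcal N_t$ be the set of particles alive at time $t$, let $X_v(t)$ be their positions, and let $N_t(D)$ be the number of them in $D$.

A *height function* is a 1-Lipschitz function $h:E\to\mathbb R$ with $h(0)=0$ such that, for some $\ell<\infty$,
$$\text{for every } x \text{ there is } x' \text{ with } |x'-x|\le\ell \text{ and } h(x')\ge h(x)+1 .$$
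Examples, with $\ell=d$, are $|x|$ and $\langle x,e\rangle$ for a unit vector $e$. Every norm is a multiple of a height function. Put
$$M_t=\max_{v\in\mathcal N_t}h(X_v(t)),\qquad \max\emptyset=-\infty .$$

### 1.3. Results

**Theorem 1.** *Suppose the motion is centred, $\xi\ge a>0$, and $p_0\equiv p_1\equiv0$. There are $c,C>0$, depending only on the motion and on $a,b,\nu,\ell$, such that*
$$\mathbb P\big(|Y-\operatorname{med}Y|\ge y\big)\le Ce^{-cy}\qquad(y\ge0)$$
*for every environment and each of the following random variables:*

*(a) $Y=M_t$, for any $t\ge0$ and any height function;*

*(b) $Y=\log(1+N_t(D))$, for any $t\ge0$ and any Borel set $D$;*

*(c) in case (RW), the first time $Y$ at which a particle visits a given nonempty set $D$.*

In particular $\operatorname{Var}M_t$ is bounded, uniformly in time and in the environment. For a random environment with values in $[a,b]$ and any law, we obtain both quenched and annealed tightness around the quenched median. This answers Kriechbaum's question, with the quenched median as centring. We do not determine the asymptotics of the median.

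Part (a) also goes beyond [9, 11, 16] when $d=1$. It needs no stationarity, mixing or continuity, allows unbounded jumps, and gives uniform exponential tails.

The next theorem needs no lower bound on $\xi$ and allows deaths.

**Theorem 2.** *Take any motion and environment as in §1.2. Suppose there are a ball $B$ and an event $\mathcal L$ with $\mathbb P(\mathcal L)>0$ such that*
$$\lim_{s\to\infty}\mathbb P(N_s(B)\le n,\ \mathcal L)=0\quad\text{for every } n. \tag{G}$$
*Let $m_t=\sup\{r:\mathbb P(M_t\ge r)>\mathbb P(\mathcal L)/2\}$. Then $(M_t-m_t)_{t\ge0}$ is tight under $\mathbb P(\,\cdot\mid\mathcal L)$. Moreover $\mathbb P(M_t\ge m_t+y)\le Ce^{-cy}$, with $c,C>0$ independent of $t$ and $y\ge0$.*

*In case (RW), if $\mathbb E N_{s_0}(\{0\})>1$ for some $s_0$, then (G) holds with $\mathcal L$ the event that the origin is occupied at arbitrarily large times.*

Thus Theorem 2 covers locally supercritical catalytic branching random walks with any set of catalysts, finite or infinite.

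Both theorems rest on an inequality for the Fisher–KPP semigroup
$$S_tf(x)=1-\mathbb E_x\prod_{v\in\mathcal N_t}\big(1-f(X_v(t))\big),\qquad f:E\to[0,1]\text{ Borel}.$$
Here and below $\|\cdot\|$ is the supremum norm.

**Theorem 3 (backward Harnack inequality).** *There are $\eta>0$ and $C_0<\infty$, and for every $\varepsilon>0$ there is $\delta_0\in(0,1/9]$, all depending otherwise only on the motion, $b$ and $\nu$, with the following property. For every environment, every $t\ge0$ and every $f$ with $0\le f\le\delta_0$,*
$$S_{t+\eta}f\le(1+\varepsilon)\,S_t(9f)+C_0\|f\|e^{-t}\quad\text{on }E .$$

In words, multiplying small initial data by 9 advances the solution by at least a fixed time, however large $t$ is.

### 1.4. Method

Our argument has a parallel in the work of Bulinskaya [6], who, developing [8], found the front of a branching random walk with finitely many catalysts by splitting the history of a leading particle in two. First the population grows at a catalyst, which amplifies small probabilities. Then single particles run to the front, and branching can be ignored during the run. The matching first-moment bound comes from an exponentially weighted renewal equation.

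In a general environment there is no branching-free region to run through. We show that a final run can nevertheless be split off from each ancestral line. It is defined by a renewal equation whose renewal times come from the motion itself. Long runs have exponentially small weight, so the run can be treated by first moments (Lemma 5).

The main point is that the splitting can be made in two ways. The runs of the first are dominated by 9 times the runs of the second, lengthened by exactly $\eta$ (Proposition 4). The rest of the process is never estimated, only compared with itself. This proves Theorem 3, and the growth phase at the origin turns it into tightness.

Two ideas are borrowed. Reducing tightness to a trade between a shift in space and a shift in time is the strategy of [11]; see also [13]. Extracting a Bernoulli part from a distribution is a device of Mineka and McDonald [19].

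## 2. Preliminaries

Let $T_t$ and $L$ be the semigroup and generator of the motion. Put $\Lambda=1+b\,\mathbb E\nu$ and
$$F(x,u)=\xi(x)\Big(1-u-\sum_kp_k(x)(1-u)^k\Big),\qquad V(x)=\partial_uF(x,0).$$
Extend $F$ from $u\in[0,1]$ to $u\in\mathbb R$ by its tangent lines at $0$ and $1$. We suppress the variable $x$. The function $F$ is concave, $F(0)=0$, and $|F'|\le\Lambda$.

For $u\in[0,1]$ we have $V-F'(u)=\xi\sum_{k\ge1}kp_k\,(1-(1-u)^{k-1})$. Hence, for all $u\ge0$,
$$0\le V-F'(u)\le\omega(u):=b\,\mathbb E[\nu\min(1,\nu u)]. \tag{2.1}$$
The function $\omega$ is nondecreasing and $\omega(u)/u$ is nonincreasing. Since $\mathbb E[\nu\log\nu]<\infty$, the integral $\Omega(r)=\int_0^r\omega(u)\,du/u$ is finite and tends to $0$ as $r\downarrow0$.

**Equations.** All equations are meant in the mild sense. Thus $\partial_tu=Lu+g$ means
$$u(t)=T_tu(0)+\int_0^tT_{t-s}g(s)\,ds,$$
where $u(0)$ is bounded and $\|g(\cdot)\|$ is locally integrable. By Fubini's theorem, the product rule holds for multiplication by an absolutely continuous function of time.

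The equation $\partial_tu=Lu+F(u)+\varphi$ has a unique solution for given $u(0)$ and $\varphi$, and *the solution is nondecreasing in $u(0)$ and in $\varphi$*. To see this, multiply by $e^{\Lambda t}$ and use Picard iteration, noting that $F(u)+\Lambda u$ is Lipschitz and nondecreasing. We call this fact the comparison principle.

By the standard first-branching decomposition [14], $u(t)=S_tf$ solves $\partial_tu=Lu+F(u)$ with $u(0)=f$. By the many-to-one formula, the first-moment semigroup
$$P_tf(x)=\mathbb E_x\sum_{v\in\mathcal N_t}f(X_v(t))$$
is the Feynman–Kac semigroup of $L+V$.

**Elementary bounds.** Mark each particle independently with probability $f$ evaluated at its position. Then $S_tf(x)$ is the probability that some particle at time $t$ is marked. So $S$ is a monotone semigroup. It is also subadditive: if $f\le\sum_jf_j$, then $S_tf\le\sum_jS_tf_j$.

Considering the event of no branching, and the first moment, gives
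$$e^{-bt}T_tf\le S_tf\le P_tf\le e^{\Lambda t}T_tf. \tag{2.2}$$
By (2.2) and the exponential Chebyshev inequality, for every $\lambda>0$ there is $\chi(\lambda)\in(0,\infty)$ such that
$$\mathbb P_x\big(\exists v\in\mathcal N_t:|X_v(t)-x|\ge y\big)\le 2d\,e^{\chi(\lambda)t-\lambda y}\qquad(t\ge0,\ y\in\mathbb R). \tag{2.3}$$
In case (RW), the probability of moving from $x$ to $x+y$ in unit time is bounded below by a positive number depending on $y$ but not on $x$.

## 3. Proof of the backward Harnack inequality

### 3.1. Two ways to split off the final run

In this section a *kernel* is a jointly measurable family $\Phi=(\Phi(s))_{s\ge0}$ of nonnegative transition kernels on $E$, acting on functions. Put
$$(\Phi*\Psi)(t)=\int_0^t\Phi(t-s)\Psi(s)\,ds,$$
$$\|\Phi\|_1=\int_0^\infty e^s\|\Phi(s)1\|\,ds,\qquad\|\Phi\|_\infty=\sup_{s\ge0}e^s\|\Phi(s)1\| .$$
Convolution is associative, and zeroth convolution powers act as the identity. We have
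$$\|\Phi*\Psi\|_1\le\|\Phi\|_1\|\Psi\|_1,\qquad\|\Phi*\Psi\|_\infty\le\|\Phi\|_\infty\|\Psi\|_1,$$
$$\|(P*\Psi)(t)1\|\le e^{\Lambda t}\|\Psi\|_1. \tag{3.1}$$
Given $\eta>0$, let $z$ denote delay by $\eta$, so that $(z\Phi)(s)=\Phi(s-\eta)1_{s\ge\eta}$. Delay commutes with convolution and multiplies both norms by $e^\eta$.

Call $\Phi$ a *splitting kernel with constant $C_0$* if $\|\Phi\|_1<\infty$ and
$$P=R+P*\Phi\quad\text{for some kernel }R\text{ with }\|R\|_\infty\le C_0 .$$
Here time runs backwards along an ancestral line from the moment of observation. One can think of $\Phi(s)$ as the weight of final runs of length $s$, and of $R(s)$ as the weight of runs not completed within time $s$.

**Proposition 4.** *There are $\eta>0$ with $e^{\Lambda\eta}\le2$, and $C_0<\infty$, depending only on the motion and $\Lambda$, such that in every environment there are splitting kernels $G_1,G_3$ with constant $C_0$ and*
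$$G_3\le 9\,zG_1 .$$

*Proof.* **Step 1: a renewal equation for the motion.** For all small $\eta$ we claim that
$$T_t=Q(t)+\int_0^tT_{t-s}\,\Theta\,k(s)\,ds,\qquad Q(t)1=\int_t^\infty k(s)\,ds. \tag{3.2}$$
Here $\Theta$ is a Markov operator, $Q$ is a kernel, and $k(s)=\eta^{-1}k_0(s/\eta)$. The probability density $k_0$ does not depend on $\eta$, is positive on $(0,\infty)$, and has mean at most $1$.

In case (RW), suppose $\eta\sum_yq_+(y)\le1$. Take $\Theta=I+\eta L$, $Q(t)=e^{-t/\eta}I$ and $k_0(s)=e^{-s}$. Then (3.2) follows by differentiating $e^{-s/\eta}T_{t-s}$ in $s$.

In case (BM), let $\tau$ be the exit time from the ball of radius $\sqrt\eta$ about the starting point, and let $k$ be its density. The exit point is uniform on the sphere and independent of $\tau$. Let $\Theta$ be the average over this sphere, and let $Q(t)$ be the transition kernel restricted to $\{\tau>t\}$. The strong Markov property gives (3.2) with $\Theta T_{t-s}$ in the integrand. These two operators commute, since both are spatial convolutions.

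**Step 2: a renewal equation for the first moment.** Put
$$\widehat T(s)=e^{-\Lambda s}T_s,\qquad R(s)=e^{-\Lambda s}Q(s),\qquad K_0(s)=e^{-\Lambda s}k(s)\Theta .$$
Let $W$ be multiplication by $V+\Lambda\in[0,2\Lambda]$. Equation (3.2) and Duhamel's formula give
$$\widehat T-\widehat T*K_0=R,\qquad P=\widehat T+P*(W\widehat T).$$
Convolve the second identity on the right by $K_0$ and subtract the result from it. This gives $P-P*K_0=R+P*(WR)$, that is,
$$P=R+P*K,\qquad K:=K_0+WR. \tag{3.3}$$
Since $\Lambda\ge1$, we have $\|R\|_\infty\le1$.

**Step 3: extracting a coin toss.** Let $\tilde k(s)=\min(k(s),k(s+\eta))$ for $s>0$, and $\tilde k(s)=0$ for $s\le0$. Its integral $\zeta\in(0,1]$ does not depend on $\eta$. Put
$$\beta(s)=e^{-\Lambda(s+\eta)}\tilde k(s)\Theta,\qquad Z=\tfrac14+\tfrac34z .$$
Both $\beta\le K_0$ and $z\beta\le K_0$ hold. So $J:=K-Z\beta$ is a nonnegative kernel. Also $\|\beta\|_1\le\zeta$, and
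$$e^{s}J(s)1\le e^{\Lambda s}J(s)1\le k(s)-\tfrac14e^{-\Lambda\eta}\tilde k(s)-\tfrac34\tilde k(s-\eta)+2\Lambda\int_s^\infty k .$$
Integrating gives $\|J\|_1\le1-\zeta+3\Lambda\eta$. Fix $\eta$ so small that
$$3\Lambda\eta<\zeta\qquad\text{and}\qquad e^{\Lambda\eta}\,\frac{\zeta}{\zeta-3\Lambda\eta}\le\frac{11}{10}.$$

Write (3.3) as $P=R+P*Z\beta+P*J$, and substitute this identity repeatedly into its last term. By (3.1), $P*J^{*n}\to0$ at each time. We obtain
$$P=R'+P*Z\Gamma,\qquad R'=\sum_{n\ge0}R*J^{*n},\qquad\Gamma=\sum_{n\ge0}\beta*J^{*n}, \tag{3.4}$$
with $\|R'\|_\infty\le(\zeta-3\Lambda\eta)^{-1}$ and $e^\eta\|\Gamma\|_1\le11/10$.

**Step 4: stopping the coin tosses.** Consider an auxiliary walk on $\mathbb Z$, started at $0$, with law $\mathrm{Pr}$. It steps up with probability $3/4$ and down with probability $1/4$. Let $\sigma_i$ be its hitting time of $i\ge1$. A step $\epsilon$ of this walk satisfies $\mathrm E\,3^{-\epsilon/2}=\sqrt3/2$, so
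$$\mathrm{Pr}(\sigma_i>n)\le3^{i/2}(\sqrt3/2)^n. \tag{3.5}$$
Note that $\frac{11}{10}\cdot\frac{\sqrt3}2<1$.

For a path $\pi$ with $n$ steps, $j$ of them up, put $\Phi_\pi=\mathrm{Pr}(\pi)\,z^j\Gamma^{*n}$. Then $\|\Phi_\pi\|_1\le\mathrm{Pr}(\pi)(11/10)^n$. Let $\pi+$ and $\pi-$ be the two one-step extensions of $\pi$. Convolving (3.4) on the right by $\Phi_\pi$ gives
$$P*\Phi_\pi=R'*\Phi_\pi+P*\Phi_{\pi+}+P*\Phi_{\pi-}.$$

Start from the empty path, and apply this identity to every path that has not yet hit $i$. After $n$ rounds, the kernels $\Phi_\pi$ still to be expanded have total norm at most $(11/10)^n\mathrm{Pr}(\sigma_i>n)$, which tends to $0$. A path that first hits $i$ at step $n$ has $(n+i)/2$ up-steps. Therefore
$$P=R_i+P*G_i,\qquad G_i=\sum_n\mathrm{Pr}(\sigma_i=n)\,z^{(n+i)/2}\,\Gamma^{*n},$$
where $R_i$ is the sum of $R'*\Phi_\pi$ over all finite paths $\pi$ that do not hit $i$. By (3.5), $\|G_i\|_1<\infty$ and
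$$\|R_i\|_\infty\le\|R'\|_\infty\sum_{n\ge0}(11/10)^n\,\mathrm{Pr}(\sigma_i>n)\le C_0\qquad(i=1,3),$$
with $C_0$ independent of the environment.

Finally, the ballot theorem gives
$$\mathrm{Pr}(\sigma_i=n)=\frac in\binom n{(n+i)/2}\Big(\frac34\Big)^{(n+i)/2}\Big(\frac14\Big)^{(n-i)/2}$$
for $n\ge i$ of the same parity as $i$. Hence, for odd $n$,
$$\frac{\mathrm{Pr}(\sigma_3=n)}{\mathrm{Pr}(\sigma_1=n)}=9\,\frac{n-1}{n+3}\le9 .$$
Comparing the two series term by term gives $G_3\le9zG_1$. ∎

### 3.2. The final run can be linearised

For a source $\varphi\ge0$, let $w[\varphi]$ be the solution of
$$\partial_tw=Lw+F(w)+\varphi,\qquad w(0)=0 .$$
It is nonnegative by the comparison principle.

**Lemma 5.** *Let $\Phi$ be a splitting kernel with constant $C_0$, and let $0\le f\le1$. Put $w=w[\Phi f]$, where $(\Phi f)(s)=\Phi(s)f$. Then for all $t\ge0$,*
$$e^{-\Omega(C_0\|f\|)}\,w(t)\le S_tf\le w(t)+C_0\|f\|e^{-t}.$$

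*Proof.* Put $U(t)=P_tf-(P*\Phi)(t)f$. By the definition of a splitting kernel, $0\le U(t)\le C_0\|f\|e^{-t}$. By Duhamel's formula,
$$\partial_tU=LU+VU-\Phi f,\qquad U(0)=f .$$
Hence $\bar u=w+U$ satisfies $\bar u(0)=f$ and
$$\partial_t\bar u=L\bar u+F(\bar u)+\psi,\qquad\psi=\int_0^U\big(V-F'(w+r)\big)\,dr .$$
By (2.1), $\psi\ge0$. The comparison principle gives $S_tf\le\bar u(t)$, which proves the upper bound.

Since $U\le\bar u$ and $\omega(u)/u$ is nonincreasing, (2.1) also gives
$$\psi\le U\,\omega(\bar u)\le\bar u\,\omega(U)\le g(t)\,\bar u,\qquad g(t):=\omega(C_0\|f\|e^{-t}).$$
Let $\varrho(t)=\exp(-\int_0^tg)$, so that $e^{-\Omega(C_0\|f\|)}\le\varrho\le1$. Then
$$\partial_t(\varrho\bar u)=L(\varrho\bar u)+F(\varrho\bar u)+\big[\varrho F(\bar u)-F(\varrho\bar u)\big]+\varrho\,[\psi-g\bar u].$$
The first bracket is nonpositive because $F$ is concave and $F(0)=0$. The second is nonpositive by the preceding bound. The comparison principle gives $S_tf\ge\varrho(t)\bar u(t)\ge\varrho(t)w(t)$. ∎

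*Proof of Theorem 3.* The equation does not depend on time, and $F(0)=0$. Therefore $w[z\varphi](t+\eta)=w[\varphi](t)$. Let $0\le f\le1/9$. Apply Lemma 5 to $G_3$ and $f$, then Proposition 4, then Lemma 5 to $G_1$ and $9f$:
$$
\begin{aligned}
S_{t+\eta}f&\le w[G_3f](t+\eta)+C_0\|f\|e^{-t}\\
&\le w[G_1(9f)](t)+C_0\|f\|e^{-t}\\
&\le e^{\Omega(9C_0\|f\|)}S_t(9f)+C_0\|f\|e^{-t}.
\end{aligned}
$$
Choose $\delta_0\le1/9$ with $e^{\Omega(9C_0\delta_0)}\le1+\varepsilon$. ∎

For $\varepsilon\le1$ and $9^n\|f\|\le\delta_0$, iterating Theorem 3 gives
$$S_{t+n\eta}f\le(1+\varepsilon)^nS_t(9^nf)+C_0\,18^n\|f\|. \tag{3.6}$$

## 4. The growth phase

In Sections 4 and 5 we assume (G) and put $\theta=\mathbb P(\mathcal L)/2$. Constants may depend on the motion, $b$, $\nu$, $\ell$, $B$, $\theta$ and the rate of convergence in (G), but on nothing else.

There is $c_B>0$ such that, for every $f:E\to[0,1]$,
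$$S_{t+1}f(x)\ge c_B\,S_tf(0)\qquad(x\in B,\ t\ge1).$$
In case (RW), let the particle move from $x$ to $0$ in unit time without branching. In case (BM), put $g=S_{t-1}f$. Comparing Gaussian densities gives $T_2g(x)\ge cT_1g(0)$ for $x\in B$. Then (2.2) gives $S_2g(x)\ge ce^{-2b-\Lambda}S_1g(0)$, as required.

Let $\mathcal F_s$ be the history up to time $s$, and mark particles according to $f$. By the branching property, for $t\ge1$ and $s\ge0$,
$$\mathbb P(\text{no particle is marked at time }s+1+t\mid\mathcal F_s)\le\exp\big(-c_B\,S_tf(0)\,N_s(B)\big). \tag{4.1}$$

**Lemma 6.** *There is $\gamma>0$ such that, if $S_tf(0)\le\theta$, then $S_sf(0)\le2e^{\gamma(s-t)}$ for all $s\ge1$.*

*Proof.* Write $u(s)=S_sf(0)$. Choose $n$ so large that the increasing concave function $r\mapsto\frac74\theta(1-e^{-c_Bnr})$ is at least $\frac32\theta$ at $r=\frac34\theta$. It is then at least $\min(2r,\frac32\theta)$ for all $r\ge0$.

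By (G) there is $t_*\ge1$ such that $\mathbb P(N_s(B)\ge n)\ge\frac74\theta$ for all $s\ge t_*-1$. So (4.1) gives
$$u(s+s')\ge\min\big(2u(s),\tfrac32\theta\big)\qquad(s\ge1,\ s'\ge t_*).$$
Put $\gamma=(\log2)/t_*$ and $j=\lfloor(t-s)/t_*\rfloor$. If $j\le0$, the claimed bound exceeds $1$. If $j\ge1$, divide $[s,t]$ into $j$ intervals of length at least $t_*$. Then $\theta\ge u(t)\ge\min(2^ju(s),\frac32\theta)$, so $u(s)\le2^{-j}\le2e^{\gamma(s-t)}$. ∎

The next proposition is the only place where Theorem 3 is used.

**Proposition 7.** *There are $\alpha\in(0,1/2]$ and $C<\infty$ such that, if $S_tf(0)\le\theta$, then*
$$S_s(\delta f)(0)\le C\delta^\alpha e^{\gamma(s-t)_+}\qquad(s\ge0,\ 0<\delta\le1).$$

*Proof.* Take $1+\varepsilon=\min(2,e^{\gamma\eta/2})$ in Theorem 3. By enlarging $C$, we may assume $\delta\le\delta_0^2$. Let $n$ be the largest integer with $18^n\le\delta^{-1/2}$. Then $9^n\delta\le\delta_0$.

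If $s-n\eta\ge1$, then (3.6) and Lemma 6 give
$$
\begin{aligned}
S_s(\delta f)(0)&\le e^{\gamma\eta n/2}\,S_{s-n\eta}f(0)+C_0\delta^{1/2}\\
&\le2e^{\gamma(s-t)}e^{-\gamma\eta n/2}+C_0\delta^{1/2}.
\end{aligned}
$$
If $s-n\eta<1$, then (2.2) and $e^{\Lambda\eta}\le2$ give $S_s(\delta f)(0)\le e^\Lambda2^n\delta\le e^\Lambda\delta^{1/2}$.

The claim follows with $\alpha=\min\big(\frac12,\frac{\gamma\eta}{4\log18}\big)$. ∎

## 5. Proof of Theorem 2

Put $f_r=1_{\{h\ge r\}}$ and $u_r(t)=S_tf_r(0)=\mathbb P(M_t\ge r)$. We begin with two simple bounds.

First, from any point, a particle raises its height by at least $1$ in unit time, without branching, with probability at least some $c_1\in(0,1)$. In case (RW), it moves to the point $x'$ in the definition of a height function. In case (BM), it lands within distance $1$ of a point $x''$ with $|x''-x|\le2\ell$ and $h(x'')\ge h(x)+2$. Iterating,
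$$S_j(\delta f_r)\ge c_1^{\,j}\,\delta f_{r-j}\qquad(j\in\mathbb N,\ 0\le\delta\le1). \tag{5.1}$$

Second, by (2.3) we can fix $\rho\ge\chi(1)$ such that, for each $t$, the probability of a particle at distance at least $\rho(1+t)$ from $0$ at time $t$ is at most $\theta/2$. By (G), the process survives almost surely on $\mathcal L$, an event of probability $2\theta$. Consequently
$$|m_t|\le\rho(1+t),\qquad\text{and}\qquad u_r(t)\le\theta\ \Longrightarrow\ r\ge-\rho(1+t). \tag{5.2}$$

**Proposition 8.** *There are $\kappa,c,C>0$ such that, if $u_r(t)\le\theta$, then*
$$u_{r+y}(t+s)\le Ce^{-cy}\qquad(y\ge0,\ 0\le s\le\kappa y).$$

*Proof.* We may assume that $y$ is large. Put
$$\lambda=\log\frac1{c_1}+\frac{\gamma+1}\alpha\ge2,\qquad\kappa=\frac1{8\max(\chi(\lambda),\rho)} .$$

Suppose first that $t<1+\kappa y$. By (5.2), $r+y\ge\frac34y-2\rho$. Also $t+s\le1+2\kappa y$. So (2.3), with exponent $1$, gives $u_{r+y}(t+s)\le Ce^{-y/2}$.

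Now suppose that $t_0:=t-\kappa y\ge1$. Put $g=S_{s+\kappa y}f_{r+y}$, so that $u_{r+y}(t+s)=S_{t_0}g(0)$. Let $j\ge1$ and $r-j\le h(x)<r-j+1$. To reach height $r+y$ from $x$, a particle must travel a distance of at least $y+j-1$. By (2.3), for $y$ larger than a constant,
$$g(x)\le2d\,e^{2\kappa y\chi(\lambda)-\lambda(y+j-1)}\le e^{-y-\lambda j}=c_1^{\,j}\delta_j,$$
where $\delta_j:=e^{-y-(\gamma+1)j/\alpha}$. Together with (5.1), this gives
$$g\le f_r+\sum_{j\ge1}S_j(\delta_jf_r).$$
By subadditivity, Lemma 6 and Proposition 7,
$$
\begin{aligned}
u_{r+y}(t+s)&\le u_r(t_0)+\sum_{j\ge1}S_{t_0+j}(\delta_jf_r)(0)\\
&\le2e^{-\gamma\kappa y}+C\sum_{j\ge1}\delta_j^\alpha e^{\gamma j}\\
&=2e^{-\gamma\kappa y}+Ce^{-\alpha y}\sum_{j\ge1}e^{-j}.
\end{aligned}
$$
This proves the claim. ∎

**Upper tail.** By definition, $u_{m_t+1}(t)\le\theta$. Proposition 8 with $s=0$ gives
$$\mathbb P(M_t\ge m_t+1+y)\le Ce^{-cy}. \tag{5.3}$$

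**Lower tail.** Let $y$ be so large that $\kappa y\ge1$ and the bound in Proposition 8 is at most $\theta$. Put $r=m_t-1-y$.

Suppose $t\ge1+\kappa y$. Then $u_r(t-\kappa y)>\theta$. Otherwise Proposition 8, with $s=\kappa y$, would give $u_{m_t-1}(t)\le\theta$, contrary to the definition of $m_t$. So (4.1) gives
$$\mathbb P(M_t<r\mid\mathcal F_{\kappa y-1})\le\exp\big(-c_B\theta N_{\kappa y-1}(B)\big).$$

Suppose instead $t<1+\kappa y$. By (5.2), $r\le2\rho-\frac34y$. On $\mathcal L$ the population is nonempty, so $M_t<r$ requires a particle at distance at least $\frac34y-2\rho$ from $0$. By (2.3), this has probability at most $Ce^{-y/2}$.

Combining the two cases, for every $t\ge0$ and $n\ge0$,
$$\mathbb P(M_t<m_t-1-y,\ \mathcal L)\le Ce^{-y/2}+e^{-c_B\theta n}+\mathbb P\big(N_{\kappa y-1}(B)\le n,\ \mathcal L\big). \tag{5.4}$$
The right side does not depend on $t$. Let $y\to\infty$ and then $n\to\infty$. Together with (5.3), this proves tightness.

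**The last assertion of Theorem 2.** Let $\mathcal L$ be the event that $0$ is occupied at arbitrarily large times. The particles whose ancestral lines are at $0$ at the times $0,s_0,2s_0,\dots$ form a supercritical Galton–Watson process. It tends to infinity with some probability $\pi_0>0$.

For rational $r\ge0$, let $\mathcal L_r$ be the event that $N_{r+js_0}(\{0\})\to\infty$ as $j\to\infty$. Let $\mathcal L'=\bigcup_r\mathcal L_r\subset\mathcal L$. At every rational time at which $0$ is occupied, the conditional probability of $\mathcal L'$ is at least $\pi_0$. By Lévy's zero–one law, $\mathcal L'=\mathcal L$ almost surely.

Particles at $0$ independently stay there without branching for time $s_0$ with a fixed positive probability. Hence $N_s(\{0\})\to\infty$ in probability on each $\mathcal L_r$, and therefore on $\mathcal L$. This is (G). ∎

## 6. Proof of Theorem 1

Assume the hypotheses of Theorem 1, and let $B$ be the ball of radius $1/2$ about $0$. On the lattice, $B=\{0\}$. We need a uniform version of (G); compare [10, Lemma 6.8] for $d=1$.

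**Lemma 9.** *We have $\mathbb P(N_s(B)\le s)\le Ce^{-cs}$ for all $s\ge0$, uniformly in the environment.*

*Proof.* At a branching event at $x$, keep two children with probability $a/\xi(x)$ and one child otherwise. The retained particles branch in two at constant rate $a$. It suffices to treat this process, and to take $s$ large.

By the central limit theorem, there is $c_0\in(0,1)$ with the following property for all large $A$. Given any vector of length at most $2\sqrt A$, the displacement of the motion over time $A$ is within $\sqrt A$ of that vector with probability at least $c_0$.

So for $j\ge1$, a particle within $(j+1)\sqrt A$ of $0$ is within $j\sqrt A$ of $0$ after time $A$ with probability at least $c_0$. From within $\sqrt A$ of $0$, it is in $B$ at any prescribed time in $[1,A+1]$ with probability at least some $c_A>0$. Using $\lfloor(t-1)/A\rfloor$ blocks of length $A$, followed by this last move, gives
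$$T_t1_B(x)\ge c_A\,c_0^{\,t/A}\qquad\Big(t\ge2,\ |x|\le\frac t{2\sqrt A}\Big). \tag{6.1}$$

Put $\rho_0=\chi(1)+1$ and $s_1=s/(4\rho_0\sqrt A)\le s/2$. The population size at time $s_1$ is geometric with mean $e^{as_1}$. By this and (2.3), outside an event of probability $e^{-as_1/2}+2de^{-s_1}$, there are at least $e^{as_1/2}$ particles at time $s_1$, all within distance
$$\rho_0s_1\le\frac{s-s_1}{2\sqrt A}$$
of $0$.

Follow one line of descent from each of them until time $s$. By (6.1), $N_s(B)$ then dominates a binomial random variable with mean at least
$$c_A\exp\Big(s\Big[\frac a{8\rho_0\sqrt A}-\frac{\log(1/c_0)}A\Big]\Big).$$
Fix $A$ so large that the bracket is positive, and apply Chebyshev's inequality. ∎

Thus (G) holds with $\mathcal L$ the whole probability space and $\theta=1/2$. All constants in Sections 4 and 5 are now independent of the environment.

In each part of Theorem 1 it suffices to prove exponential tails around some deterministic number. Every median then lies within a bounded distance of that number.

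**Part (a).** Use (5.3), and (5.4) with $n=\kappa y-1$, together with Lemma 9.

**Part (b).** Write $N=N_t(D)$. For $r\ge0$ put
$$\phi(r)=S_t(e^{-r}1_D)(0)=1-\mathbb E(1-e^{-r})^N .$$
This function is continuous and nonincreasing, and tends to $0$. Let $\mu=\min\{r\ge0:\phi(r)\le1/2\}$. Proposition 7 gives
$$(1-e^{-1})\,\mathbb P(N\ge e^{\mu+y})\le\phi(\mu+y)\le Ce^{-\alpha y}.$$
This proves the upper tail bound for $Y=\log(1+N)$.

Since $Y\ge0$, for the lower tail we need only consider large $y$ with $y\le\mu$. Then $\frac12=\phi(\mu)\le e^{\Lambda t-\mu}$, so $t\ge(y-\log2)/\Lambda$. Put
$$\kappa'=\min\Big(\frac\alpha{2\gamma},\frac1{2\Lambda}\Big),\qquad f=e^{y-\mu}1_D .$$
For large $y$ we have $t-\kappa'y\ge1$ and $\kappa'y\ge1$.

If $S_{t-\kappa'y}f(0)\le\frac12$, Proposition 7 would give $\frac12=S_t(e^{-y}f)(0)\le Ce^{-\alpha y/2}$, which is false for large $y$. Hence $S_{t-\kappa'y}f(0)>\frac12$. By (4.1) and Lemma 9,
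$$\mathbb E(1-e^{y-\mu})^N=1-S_tf(0)\le\mathbb E\,e^{-c_BN_{\kappa'y-1}(B)/2}\le Ce^{-cy}.$$
On the event $\{1+N\le e^{\mu-y}\}$ we have $(1-e^{y-\mu})^N\ge e^{-1}$. Therefore $\mathbb P(Y\le\mu-y)\le Ce^{-cy}$.

**Part (c).** This part needs only the growth phase. Put $u(t)=\mathbb P(Y\le t)$. Considering the descendants of the particles at $0$ at time $s$ gives
$$1-u(s+1+t)\le\mathbb E\,e^{-u(t)N_s(B)}. \tag{6.2}$$
Since $u(1)>0$, Lemma 9 shows that $\mu=\inf\{t:u(t)>1/2\}$ is finite. It also gives $\mathbb P(Y>\mu+2+s)\le Ce^{-cs}$.

The proof of Lemma 6 uses only an inequality of the form (6.2), so its conclusion applies to $u$. If $\mu\ge1$, then $u(\mu-1)\le1/2$, and hence $u(s)\le2e^{\gamma(s-\mu+1)}$ for $s\ge1$. Since $u$ is nondecreasing, this gives the lower tail bound. If $\mu<1$, that bound is trivial. ∎

## 7. Two complements

The uniformity in Theorem 1 controls all directions at once.

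**Corollary 10.** *Under the hypotheses of Theorem 1, let $\mathcal K_t$ be the convex hull of the particles at time $t$. There are compact convex sets $\overline{\mathcal K}_t$, deterministic given the environment, such that*
$$\mathbb E\,d_{\mathrm H}(\mathcal K_t,\overline{\mathcal K}_t)\le C\log(2+t).$$
*Here $d_{\mathrm H}$ is Hausdorff distance, and $C$ does not depend on $t$ or on the environment.*

*Proof.* Let $H(e)=\max_v\langle X_v(t),e\rangle$ be the support function of $\mathcal K_t$. Let $\overline{\mathcal K}_t$ have support function $\mathbb EH$. The Hausdorff distance equals $\sup_{|e|=1}|H(e)-\mathbb EH(e)|$.

The function $H$ has Lipschitz constant $\max_v|X_v(t)|$, whose mean is at most $C(1+t)$ by (2.3). So, at a bounded cost in expectation, we may restrict the supremum to a $(1+t)^{-1}$-net of the sphere with at most $C(1+t)^{d-1}$ points. Theorem 1(a) and a union bound finish the proof. ∎

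The order $\log t$ is optimal for $d\ge2$. For binary branching Brownian motion with rate $1$, $\overline{\mathcal K}_t$ is a ball of radius $\sqrt2t-\frac3{2\sqrt2}\log t+O(1)$ by [4]. The farthest particle is at distance $\sqrt2t+\frac{d-4}{2\sqrt2}\log t+O_{\mathbb P}(1)$ by [18].

**The environment must not depend on time.** Take binary branching Brownian motion on $\mathbb R$ with a large rate $b$ in the moving interval $\{|x-2t-x_0|\le1\}$, and rate $1$ elsewhere. Let $h(x)=x$. For large $x_0$, with positive probability no particle ever enters the interval, and then $M_t/t\to\sqrt2$. For large $b$, with positive probability some particle enters it and has descendants inside it forever, and then $\liminf M_t/t\ge2$. No centring makes $M_t$ tight.

## References

1. L. Addario-Berry, A. Arellano Arias, J. Lin, *A shape theorem for BBM in a periodic environment*, arXiv:2507.10515.
2. L. Addario-Berry, B. Reed, *Minima in branching random walks*, Ann. Probab. 37 (2009), 1044–1079.
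3. J. Berestycki, D. Geldbach, M. Pain, *Polynomial slowdown in an angle-dependent 2d branching Brownian motion*, arXiv:2506.10623.
4. M. Bramson, *Maximal displacement of branching Brownian motion*, Comm. Pure Appl. Math. 31 (1978), 531–581.
5. M. Bramson, O. Zeitouni, *Tightness for a family of recursion equations*, Ann. Probab. 37 (2009), 615–653.
6. E. Vl. Bulinskaya, *Spread of a catalytic branching random walk on a multidimensional lattice*, Stochastic Process. Appl. 128 (2018), 2325–2340; arXiv:1606.01285.
7. E. Vl. Bulinskaya, *Fluctuations of propagation front in catalytic branching walk*, arXiv:1908.05100.
8. Ph. Carmona, Y. Hu, *The spread of a catalytic branching random walk*, Ann. Inst. Henri Poincaré Probab. Stat. 50 (2014), 327–351.
9. J. Černý, F. Dalessi, *Tightness of the maximum of branching random walk in random environment and zero-crossings of solutions to discrete parabolic differential equations*, arXiv:2601.09214.
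10. J. Černý, A. Drewitz, *Quenched invariance principles for the maximal particle in branching random walk in random environment and the parabolic Anderson model*, Ann. Probab. 48 (2020), 94–146.
11. J. Černý, A. Drewitz, P. Oswald, *On the tightness of the maximum of branching Brownian motion in random environment*, Ann. Probab. 53 (2025), 509–543.
12. F. Comets, S. Popov, *On multidimensional branching random walks in random environment*, Ann. Probab. 35 (2007), 68–114; and *Shape and local growth for multidimensional branching random walks in random environment*, ALEA 3 (2007).
13. F. M. Dekking, B. Host, *Limit distributions for minimal displacement of branching random walks*, Probab. Theory Related Fields 90 (1991), 403–426.
14. N. Ikeda, M. Nagasawa, S. Watanabe, *Branching Markov processes I–III*, J. Math. Kyoto Univ. 8–9 (1968–69).
15. X. Kriechbaum, *Subsequential tightness for branching random walk in random environment*, Electron. Commun. Probab. 26 (2021).
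16. X. Kriechbaum, *Tightness for branching random walk in a space-inhomogeneous random environment*, arXiv:2408.01555.
17. E. Lubetzky, C. Thornett, O. Zeitouni, *Maximum of branching Brownian motion in a periodic environment*, arXiv:1812.04189.
18. B. Mallein, *Maximal displacement in the d-dimensional branching Brownian motion*, Electron. Commun. Probab. 20 (2015), no. 76.
19. J. Mineka, *A criterion for tail events for sums of independent random variables*, Z. Wahrsch. Verw. Gebiete 25 (1973); D. R. McDonald, *On local limit theorem for integer-valued random variables*, Theory Probab. Appl. 24 (1980).
20. Y. Nishimori, Y. Shiozawa, *Limiting distributions for the maximal displacement of branching Brownian motions*, J. Math. Soc. Japan 74 (2022).
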